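\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cant}{2^{\N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\TLN}{\T_{\mathsf{LN}}}
\newcommand{\Tsep}{\T_{\mathsf{sep}}}
\newcommand{\Tlab}{\T_{\mathsf{lab}}}
\newcommand{\Tdiag}{\T_{\mathsf{diag}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\pick}{pick}
\DeclareMathOperator{\walk}{walk}

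\begin{document}

\title{Weiss's question and the ergodicity of Martin measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that at least one of two open problems on countable Borel equivalence relations (CBERs) has a positive answer.
Either every Borel homomorphism from Turing equivalence to $E_0$ is trivial on a cone, as predicted by Martin's conjecture, or every Borel action of a countable amenable group is hyperfinite, as asked by Weiss.
The second alternative also includes the hyperfiniteness of Borel graphs of subexponential growth or finite asymptotic separation index, and of the relations generated by commuting countable-to-one Borel functions.
The link is a single expansion problem in the sense of Banerjee--Chen: Cantor's diagonal argument, with an output that the equivalence class determines up to finitely many digits.
We prove that if this problem is solvable on every CBER, then so is the problem of choosing a \emph{random} real up to finitely many digits.
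We do not determine which alternative holds.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

This paper concerns the question of which structures can be placed, in a Borel way, on the classes of a \defn{countable Borel equivalence relation (CBER)}.
Its best known instance is \defn{hyperfiniteness}, which amounts to placing a transitive $\Z$-action on each class.
Another instance comes from computability theory, where one asks which objects can be assigned to Turing degrees.
We prove an implication between a central open problem of each kind.
See \cite{Kcber} for general background.

\subsection{Two problems}

Weiss \cite{W} asked in 1984 whether every Borel action of a countable amenable group has a hyperfinite orbit equivalence relation.
The answer is positive for abelian groups \cite{GJ}, locally nilpotent groups \cite{SS}, polycyclic groups \cite{CJMST}, and groups of growth $\exp(O(r^{0.15}))$ \cite{GMRS}.

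The question has a syntactic form.
Banerjee and Chen \cite{BC}, building on \cite{CK}, showed that the structure available for free on every CBER is exactly what can be defined in $\mathcal{L}_{\omega_1\omega}$ from a theory $\TLN \sqcup \Tsep$, which provides Lusin--Novikov functions and a countable separating family.
Write $\T_\Gamma$ for the theory of transitive $\Gamma$-actions.
By their theorem, Weiss's question asks for an interpretation
\[
\T_\Z \longrightarrow \T_\Gamma \sqcup \TLN \sqcup \Tsep
\]
for each countable amenable group $\Gamma$.

For the second problem, let $E_0$ be eventual equality on $\Cant$, and let $\equiv_T$ be Turing equivalence.
A homomorphism from $\equiv_T$ to an equivalence relation $F$ is \defn{trivial on a cone} if it maps some Turing cone into a single $F$-class.
One says that \defn{Martin measure is $E_0$-ergodic} if every Borel homomorphism from $\equiv_T$ to $E_0$ is trivial on a cone.
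Thomas \cite{Tho} showed that this follows from Martin's conjecture for Borel functions.
Whether it is true is open; see \cite{MSS}, \cite[\S6]{DM}.

Our main result is that these two problems cannot both have negative answers.
To state it in full, let $\rho$ be a Borel extended metric on $X$ whose balls of finite radius are finite.
Let $k_\rho(r) \le \infty$ be the least number of Borel sets covering $X$ such that, within each of them, the equivalence relation generated by the pairs at distance $\le r$ has finite classes.
Up to an additive $1$, this is the Borel separation index function of \cite{GMRS}.

\begin{theorem}[see Section~\ref{sec:conclusion}]
\label{intro:main}
At least one of the following holds.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item \label{alt:A}
Martin measure is $E_0$-ergodic.
\item \label{alt:B}
All of the following CBERs are hyperfinite:
\begin{enumerate}[label=\textup{(\roman*)}]
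\item the orbit equivalence relation of any Borel action of a countable amenable group;
\item the finite distance relation of any $\rho$ as above with $\liminf_{r \to \infty} r^{-1}\log k_\rho(r) = 0$;
\item the relation generated by any countable family of commuting countable-to-one Borel functions.
\end{enumerate}
\end{enumerate}
\end{theorem}

Item (ii) covers Borel graphs of uniformly subexponential growth and locally finite Borel graphs of finite asymptotic separation index.
It also contains part (2) of Conjecture~F in \cite{GMRS}.
Item (iii) is known for bounded-to-one functions \cite{SWY}.
Its analogue for arbitrary Borel functions was recently refuted in \cite{BILV}, whose authors regard this as evidence against (iii).
By Theorem~\ref{intro:main}, a counterexample to any of (i)--(iii) would prove that Martin measure is $E_0$-ergodic.
In the other direction, a counterexample to Martin's conjecture with values in $E_0$ would answer Weiss's question for all amenable groups.

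\subsection{Diagonalization modulo finite}

The two alternatives are connected through the following problem.

\begin{definition}
\label{def:diag}
Let $E$ be a CBER on $X$ and $u : X \to \Cant$ a Borel map.
A \defn{tail diagonalizer} for $u$ is a Borel map $v : X \to \Cant$ such that
\[
x \mathrel{E} y \implies v(x) \mathrel{E_0} v(y) \ \text{ and } \ v(x) \ne u(y).
\]
\end{definition}

In the language of \cite{BC}, the map $u$ is a structuring by the theory $\Tlab$ of nonempty sets with unary relations $(P_n)_{n \in \N}$.
A tail diagonalizer is an expansion of it to the theory $\Tdiag$, which has further unary relations $(Q_n)_{n \in \N}$ and the axioms
\[
\forall x, y \bigvee_m \bigwedge_{n \ge m} (Q_n(x) \leftrightarrow Q_n(y)),
\qquad
\forall x, y \bigvee_n \neg(Q_n(x) \leftrightarrow P_n(y)).
\]
If $v$ is required to be exactly $E$-invariant, the problem is unsolvable in general, by a theorem of Friedman \cite{Fri}.

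\begin{example}
Suppose $E$ is hyperfinite.
Write it as an increasing union of Borel equivalence relations $F_n$ with classes of size $\le 2^n$, and split $\N$ into intervals $I_n$ of length $n+1$.
Let $v(x)|I_n$ be the first word that differs from $u(y)|I_n$ for all $y \mathrel{F_n} x$.
Then $v$ is a tail diagonalizer for $u$.
\end{example}

A tail diagonalizer only has to avoid a countable set on each class.
We show that if this can always be done, then one can avoid an arbitrary null set.
Let $\lambda$ be the fair coin-flipping measure on $\Cant$.

\begin{definition}
\label{def:seeds}
A CBER $E$ on $X$ \defn{has seeds} if for every Borel $N \subseteq X \times \Cant$ with $\lambda$-null sections $N_x$, there is a Borel homomorphism $\theta$ from $E$ to $E_0$ such that $\theta(x) \notin N_x$ for all $x \in X$.
\end{definition}

\begin{theorem}[see Theorem~\ref{thm:equiv}]
\label{intro:equiv}
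The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item Martin measure is not $E_0$-ergodic.
\item Every Borel map from a CBER to $\Cant$ has a tail diagonalizer.
\item There is an interpretation $\Tdiag \to \Tlab \sqcup \TLN \sqcup \Tsep$ fixing the symbols $P_n$.
\item Every CBER has seeds.
\end{enumerate}
\end{theorem}

The implication (i)$\implies$(iv) is proved by one Borel game.
In each round, one player names a probability measure, and the other answers with a set of small measure in which he hopes to catch the value of a given homomorphism.
A winning strategy for the second player could be played against at random, by the minimax theorem, and this contradicts the strong ergodicity of Bernoulli shifts.
A winning strategy for the first player produces the measure from which seeds are extracted.

To deduce Theorem~\ref{intro:main}, we give for each relation in \ref{alt:B} a randomized construction of a hyperfiniteness witness.
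It succeeds almost surely on each class and is insensitive to finitely many of the random bits, so it can be run on a seed.

\subsection{Related work and limitations}

Martin's conjecture is known for uniformly invariant functions and, in its first part, for regressive functions \cite{SlSt} and order-preserving functions \cite{LS}.
Steifer \cite{St} recently showed that countable-to-one Borel invariant functions have cofinal range.
Like us, he studies such a function on the joins of a fixed real with a random one.
Pushforwards of Martin measure, and their comparison with Lebesgue measure, are considered in \cite{Marks} and \cite{LS}.
Invariant constructions of random and generic reals were studied by Day and Marks \cite{DM} in connection with a question of Slaman and Steel.
To our knowledge, no implication between \ref{alt:A} and Weiss's question has appeared before.

Several ingredients are borrowed.
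The coding of strategies into the outcome of a game is from Martin's proof of the cone theorem \cite{Mar68}.
The use of minimax to get a measure follows Kelley \cite{Kel}, and its combination with a Fubini argument follows Christensen's work on pathological submeasures \cite{Chr}.
That uniformly amenable graphs have randomized hyperfiniteness witnesses is due to Elek and Tim\'ar \cite{ET}.
Lemma~\ref{lem:pick} is the correlated sampling of \cite{KT}, \cite{Hol}.
Proposition~\ref{prop:separation} is a variant of Ozawa's theorem \cite{Oz} that subexponential dimension growth implies property~A.

We stress that we prove neither \ref{alt:A} nor \ref{alt:B} on its own, and both may be true.
Also, \ref{alt:B} does not include arbitrary amenable CBERs or arbitrary increasing unions of hyperfinite ones; see Remark~\ref{rmk:limits}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Descriptive set theory}

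We work in ZFC and follow \cite{Kcdst}.
A \defn{homomorphism} from $E$ to $F$ is a map $f$ with $x \mathrel{E} y \implies f(x) \mathrel{F} f(y)$, and a \defn{reduction} is one for which the converse also holds.
We use the Lusin--Novikov theorem \cite[18.10]{Kcdst} without comment to see that sets defined by quantifying over a class are Borel.
A CBER is \defn{measure-hyperfinite} if, for every Borel probability measure, its restriction to some conull Borel set is hyperfinite.

We will use the following results.
\begin{enumerate}[label=(F\arabic*)]
\item \label{fact:FM}
Every CBER is induced by a Borel action of the free group $\F_\omega$ \cite{FM}.
\item \label{fact:DJK}
A CBER that is an increasing union of smooth Borel equivalence relations is hyperfinite, and every hyperfinite CBER has a Borel reduction to $E_0$ \cite[5.1, 7.1]{DJK}.
\item \label{fact:KST}
A Borel graph of bounded degree has a proper Borel coloring with finitely many colors \cite[4.6]{KST}.
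\item \label{fact:JS}
Let $\F_2$ act by shift on $2^{\F_2}$ with the coin-flipping measure.
Every Borel homomorphism from the orbit equivalence relation, restricted to an invariant conull Borel set, to $E_0$ maps a conull set into one $E_0$-class (\cite{JS}; see \cite[A4.1]{HK}).
\item \label{fact:det}
If $T$ is a nonempty pruned tree on an arbitrary discrete set, then every game on $T$ with Borel payoff is determined (\cite{Mar75}; see \cite[20.5]{Kcdst}).
\end{enumerate}

\subsection{Turing degrees}

The \defn{cone} with base $c \in \Cant$ is $\{x \mid x \ge_T c\}$.
A countable intersection of cones contains a cone.
By \ref{fact:det} and \cite{Mar68}, every $\equiv_T$-invariant Borel set contains a cone or is disjoint from one.
The join $a \oplus b$ has the digits of $a$ in the even positions and those of $b$ in the odd positions.
We fix a numbering of the clopen subsets of $\Cant$ and code sequences of clopen sets by reals.

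\begin{lemma}
\label{lem:into-turing}
Let $E$ be a CBER on $X$ and $c : X \to \Cant$ be Borel.
There is a Borel homomorphism $h$ from $E$ to $\equiv_T$ with $h(x) \ge_T c(x)$ for all $x$.
\end{lemma}
\begin{proof}
Fix an action as in \ref{fact:FM}, identify $\F_\omega \times \N$ computably with $\N$, and put $h(x)(\gamma,k) := c(\gamma x)(k)$.
Then $h(\delta x)(\gamma,k) = h(x)(\gamma\delta,k)$, so $h(\delta x) \le_T h(x)$ for all $\delta$ and $x$.
\end{proof}

\begin{lemma}
\label{lem:ae-constant}
Let $\psi$ be a Borel homomorphism from $\equiv_T$ to a measure-hyperfinite CBER $F$, and let $z \in \Cant$.
Then there is an $F$-class containing $\psi(z \oplus \omega)$ for $\lambda$-almost every $\omega$.
\end{lemma}
\begin{proof}
Identify $\N$ computably with $\F_2$.
The shift preserves Turing degrees, so $f(\omega) := \psi(z \oplus \omega)$ is a homomorphism from its orbit equivalence relation to $F$.
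Choose an $f_*\lambda$-conull Borel set $A$ on which $F$ is hyperfinite, and a Borel reduction $\pi$ of $F|A$ to $E_0$.
The conull set $f^{-1}(A)$ contains a shift-invariant conull Borel set.
Apply \ref{fact:JS} to $\pi \circ f$ on that set.
\end{proof}

\subsection{Measures on Cantor space}

For a finite word $t$, let $[t] \subseteq \Cant$ be the set of its extensions.
The first lemma is a uniform version of the usual description of null sets.

\begin{lemma}
\label{lem:tests}
Let $\nu$ be a Borel probability measure on $\Cant$, let $S$ be standard Borel, and let $N \subseteq S \times \Cant$ be Borel with $\nu$-null sections.
There are clopen sets $D_k(s)$, for $k \in \N$, depending in a Borel way on $s$, such that
\[
\sum_k \nu(D_k(s)) < \infty
\quad\text{and}\quad
N_s \subseteq \limsup_k D_k(s).
\]
\end{lemma}
\begin{proof}
Call a set \emph{fiberwise open} if it has the form $\bigcup_t S_t \times [t]$ with each $S_t \subseteq S$ Borel.
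Call a Borel set $B$ \emph{regular} if for each $\eps > 0$ there is a fiberwise open $O \supseteq B$ with $\nu(O_s \setminus B_s) < \eps$ for all $s$.
Countable unions and finite intersections of regular sets are regular.
So are countable intersections: approximate the intersection by a finite one, whose length is a Borel function of $s$.
The rectangles $S' \times [t]$ and their complements are regular, so every Borel set is.

Choose fiberwise open sets $O^j = \bigcup_t S^j_t \times [t] \supseteq N$ whose sections have measure $< 2^{-j}$.
Let $D_{j,t}(s)$ be $[t]$ if $s \in S^j_t$ and $s \notin S^j_{t'}$ for every proper initial segment $t'$ of $t$, and let it be empty otherwise.
For fixed $j$ these sets partition $O^j_s$.
Now enumerate the pairs $(j,t)$.
\end{proof}

\begin{lemma}
\label{lem:minimax}
Let $\mathcal{A}$ be a family of clopen subsets of $\Cant$, and let $\eps > 0$.
Suppose every Borel probability measure gives measure $< \eps$ to some member of $\mathcal{A}$.
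Then there are $\ell \ge 1$ and sets $C_t \in \mathcal{A}$, for $t \in 2^\ell$, such that each point lies in $C_t$ for fewer than $\eps 2^\ell$ values of $t$.
\end{lemma}
\begin{proof}
The sets $\{\mu \mid \mu(C) < \eps\}$, for $C \in \mathcal{A}$, form an open cover of the compact space of probability measures.
So we may assume $\mathcal{A} = \{C^1,\dots,C^m\}$ is finite.
Consider the matrix game whose rows are the atoms of the finite algebra generated by $\mathcal{A}$, whose columns are the $C^i$, and whose entry is $1$ if the atom lies in the set and $0$ otherwise.
Its value is $\max_\mu \min_i \mu(C^i) < \eps$.
By von Neumann's minimax theorem there is a probability vector $(q_i)$ with $\max_y \sum_i q_i 1_{C^i}(y) < \eps$.
The inequality is strict, so we may take the $q_i$ to be multiples of some $2^{-\ell}$, with $\ell \ge 1$.
List each $C^i$ exactly $q_i2^\ell$ times.
\end{proof}

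\begin{lemma}
\label{lem:extract}
Let $\nu$ be a nonatomic Borel probability measure on $\Cant$.
There is a continuous homomorphism $g$ from $E_0$ to $E_0$ such that $g_*\nu \le e^2 \lambda$.
\end{lemma}
\begin{proof}
We choose integers $0 = m_0 < m_1 < \cdots$ and functions $g_n : \Cant \to 2$, with $g_n$ depending only on the digits in $[m_n, m_{n+1})$, such that
\begin{equation}
\label{eq:balanced}
\nu\bigl([t] \cap g_n^{-1}(i)\bigr) \le \tfrac12(1 + 2^{-n})\, \nu([t])
\qquad \text{for all } t \in 2^{m_n},\ i \in 2.
\end{equation}
Given $m_n$, consider the finitely many conditional measures $\nu_t := \nu(\,\cdot \mid [t])$, for $t \in 2^{m_n}$ with $\nu([t]) > 0$.
They are nonatomic.
By compactness, for any $\eta > 0$ we may take $m_{n+1}$ so large that each $\nu_t$ gives measure $\le \eta$ to every cylinder of length $m_{n+1}$.
If $g_n$ is chosen uniformly at random, then $\nu_t(g_n^{-1}(1))$ has mean $1/2$ and variance at most $\eta/4$.
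For small $\eta$, Chebyshev's inequality and a union bound over $t$ give a $g_n$ satisfying \eqref{eq:balanced}.

Put $g(y) := (g_n(y))_n$.
This is a homomorphism, because each digit of $y$ affects only one digit of $g(y)$.
The functions $g_0,\dots,g_{n-1}$ depend only on the first $m_n$ digits.
So by \eqref{eq:balanced} and induction, each cylinder of length $n$ has $g_*\nu$-measure at most $2^{-n}\prod_{k<n}(1+2^{-k}) \le e^2 2^{-n}$.
\end{proof}

\section{Tail invariants of Turing degrees}
\label{sec:turing}

\subsection{The game}

In this subsection, $F$ is a measure-hyperfinite CBER on $\Cant$, for example $E_0$, and $\psi$ is a Borel homomorphism from $\equiv_T$ to $F$.

\begin{theorem}
\label{thm:random}
There is a Borel probability measure $\nu$ on $\Cant$ with the following property.
For every standard Borel space $S$ and every Borel $N \subseteq S \times \Cant$ with $\nu$-null sections, there is a Borel map $c : S \to \Cant$ such that
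\[
x \ge_T c(s) \implies \psi(x) \notin N_s .
\]
\end{theorem}

It matters for what follows that the base $c(s)$ of the cone is Borel in $s$.

\begin{definition}
The game $\mathcal{G}(\psi)$ is played in rounds $n = 0,1,2,\dotsc$.
In round $n$:
\begin{itemize}
\item player I plays a Borel probability measure $\mu_n$ on $\Cant$ and a bit $a_n$;
\item player II then plays a clopen set $C_n$ with $\mu_n(C_n) < 2^{-n}$ and a bit $b_n$.
\end{itemize}
The \defn{outcome} of the run is the real $a \oplus b \oplus (C_n)_n$; the measures are not recorded in it.
If $x$ is the outcome, then II wins iff the $F$-class of $\psi(x)$ meets $\limsup_n C_n$.
\end{definition}

Player II can always play $C_n = \emptyset$, so the legal positions form a pruned tree.
The winning condition is a Borel condition on the outcome, which depends continuously on the run.
Hence $\mathcal{G}(\psi)$ is determined by \ref{fact:det}.

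\begin{lemma}
\label{lem:II}
Player II has no winning strategy in $\mathcal{G}(\psi)$.
\end{lemma}
\begin{proof}
Let $\tau$ be a strategy for II.
We first restrict I to a finitely branching tree of positions consistent with $\tau$, starting from the empty position.

Let $p$ be a position in the tree, reached after $n$ rounds, and let $i$ be a bit.
For each measure $\mu$, let $C(\mu)$ be the set that $\tau$ plays at $p$ in reply to $(\mu,i)$.
Since $\mu(C(\mu)) < 2^{-n}$, Lemma~\ref{lem:minimax} gives $\ell = \ell(p,i) \ge 1$ and measures $\mu_t$, for $t \in 2^\ell$, such that
\begin{equation}
\label{eq:thin}
|\{t \in 2^\ell \mid y \in C(\mu_t)\}| < 2^{\ell - n}
\qquad \text{for all } y \in \Cant.
\end{equation}
The successor of $p$ labeled $(i,t)$ is obtained by playing $(\mu_t,i)$ and letting $\tau$ reply.

Each position in the tree is named by a finite sequence of labels.
The numbers $\ell(p,i)$ and the replies of $\tau$ are integer-valued functions of these names, so they are all computable from a single real $z$.

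Given $\omega \in \Cant$, put $a := z \oplus \omega$ and define a run as follows.
In round $n$, at position $p$, player I reads the next $\ell(p,a_n)$ unread digits of $\omega$, calls the resulting word $t$, and moves to the successor labeled $(a_n,t)$.
Let $C_n(\omega)$ be the set played by II in this round.

The outcome computes $a$, and the whole outcome can be computed from $z$ and $\omega$.
So the outcome is Turing equivalent to $z \oplus \omega$.
By Lemma~\ref{lem:ae-constant}, there is an $F$-class $R$ that contains the $\psi$-image of the outcome for almost every $\omega$.

At least $n$ digits of $\omega$ are read before round $n$, and $a_n$ is either a digit of $z$ or one of the first $n$ digits of $\omega$.
So $p$ and $a_n$ are determined by the digits already read.
Conditionally on those digits, $t$ is uniformly distributed.
By \eqref{eq:thin},
\[
\lambda\{\omega \mid y \in C_n(\omega)\} \le 2^{-n}
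\qquad \text{for all } y \in \Cant .
\]
Since $R$ is countable, the Borel--Cantelli lemma shows that $R \cap \limsup_n C_n(\omega) = \emptyset$ for almost every $\omega$.
Thus I wins almost all of these runs, and $\tau$ is not winning.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
By Lemma~\ref{lem:II}, player I has a winning strategy $\sigma$.
Let $P$ be the set of finite sequences of moves that II can legally make against $\sigma$.
This set is countable.
For $p \in P$, let $(\mu_p,a_p)$ be the next move of $\sigma$, and let $z$ be a real computing the map $p \mapsto a_p$.
Choose weights $w_p > 0$ with sum $1$, and put
\[
\nu := \sum_{p \in P} w_p\, \mu_p .
\]

Call a sequence $\vec{C} = (C_0,\dots,C_{n-1})$ of clopen sets \emph{admissible} if $((C_j,b_j))_{j<n} \in P$ for all choices of bits $b_0,\dots,b_{n-1}$.
The empty sequence is admissible.
For admissible $\vec{C}$, let $\eps(\vec{C})$ be $2^{-n}$ times the least weight of these $2^n$ elements of $P$.
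Since $\mu_p \le \nu/w_p$,
\begin{equation}
\label{eq:extend}
\text{if $C$ is clopen and $\nu(C) < \eps(\vec{C})$, then $(C_0,\dots,C_{n-1},C)$ is admissible.}
\end{equation}

Now let $N$ be given.
Fix $s \in S$, and let $D_k = D_k(s)$ be as in Lemma~\ref{lem:tests}.
We group the $D_k$ into blocks
\[
B_j := \bigcup_{k_j \le k < k_{j+1}} D_k ,
\]
and give the even blocks to one run of the game and the odd blocks to another.
Write $\vec{B}^j$ for the sequence of those $B_i$ with $i < j$ and $i \equiv j \pmod 2$.
Its last term, if any, is $B_{j-2}$, so it is determined by $k_0,\dots,k_{j-1}$.
We may therefore define $k_j$ recursively as the least integer greater than $k_{j-1}$ (with $k_{-1} := -1$) such that
\[
\sum_{k \ge k_j} \nu(D_k) < \eps(\vec{B}^j).
\]
This makes sense: $\vec{B}^0$ and $\vec{B}^1$ are empty, and if $\vec{B}^j$ is admissible, then $\nu(B_j) < \eps(\vec{B}^j)$, so $\vec{B}^{j+2}$ is admissible by \eqref{eq:extend}.
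Put
\[
c(s) := z \oplus (B_j)_j ,
\]
which is Borel in $s$.

Suppose $x \ge_T c(s)$, and let $i \in \{0,1\}$.
Let II play $(B_{2n+i}, x(n))$ in round $n$ against $\sigma$.
These moves are legal by admissibility.
The outcome computes $x$, and it is computable from $x$ because $x \ge_T c(s)$.
So its $\psi$-image is $F$-equivalent to $\psi(x)$.
Since I wins, $\psi(x) \notin \limsup_n B_{2n+i}$.
This holds for both values of $i$, so $\psi(x)$ is not in $\limsup_j B_j = \limsup_k D_k$, which contains $N_s$.
\end{proof}

\begin{corollary}
\label{cor:target}
Some cone is mapped by $\psi$ into a Borel set on which $F$ is hyperfinite.
Hence if $\psi$ is not trivial on a cone, then Martin measure is not $E_0$-ergodic.
\end{corollary}
\begin{proof}
Let $A$ be a $\nu$-conull Borel set on which $F$ is hyperfinite.
By Theorem~\ref{thm:random}, with $S$ a single point, $\psi$ maps a cone with some base $c$ into $A$.
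Let $\pi$ be a Borel reduction of $F|A$ to $E_0$.
Then $x \mapsto \pi(\psi(x \oplus c))$ is a Borel homomorphism to $E_0$, and it is trivial on a cone only if $\psi$ is.
\end{proof}

\subsection{Seeds}

We now prove Theorem~\ref{intro:equiv}, with one more equivalent condition.

\begin{theorem}
\label{thm:equiv}
The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item \label{eq:nonergodic}
Martin measure is not $E_0$-ergodic.
\item \label{eq:diag}
For every CBER $E$ on $X$, every Borel map $X \to \Cant$ has a tail diagonalizer.
\item \label{eq:interp}
There is an interpretation $\Tdiag \to \Tlab \sqcup \TLN \sqcup \Tsep$ fixing the symbols $P_n$.
\item \label{eq:seeds}
Every CBER has seeds.
\item \label{eq:mh}
Some Borel homomorphism from $\equiv_T$ to a measure-hyperfinite CBER is not trivial on a cone.
\end{enumerate}
\end{theorem}
\begin{proof}
\ref{eq:nonergodic}$\implies$\ref{eq:mh} is clear.
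The converse is Corollary~\ref{cor:target}, after embedding the target space into $\Cant$ and extending the relation by equality.

\ref{eq:diag}$\iff$\ref{eq:interp}:
By \cite[\S3.4]{BC}, for theories $\T \subseteq \T'$, every $\T$-structuring of a CBER expands to a $\T'$-structuring iff there is an interpretation $\T' \to \T \sqcup \TLN \sqcup \Tsep$ that is the identity on the language of $\T$.
Apply this to $\Tlab \subseteq \Tdiag$.

\ref{eq:seeds}$\implies$\ref{eq:diag}:
Given $u$, take $N_x := \{u(y) \mid y \mathrel{E} x\}$.

\ref{eq:diag}$\implies$\ref{eq:nonergodic}:
On the Borel set $\{(x,y) \mid y \le_T x\}$, call two pairs equivalent if their first coordinates are Turing equivalent.
This is a CBER.
Let $v$ be a tail diagonalizer for $u(x,y) := y$, and put $\psi(x) := v(x,x)$.
Then $\psi$ is a homomorphism from $\equiv_T$ to $E_0$, and $\psi(x) \not\le_T x$ for all $x$.
If $\psi$ mapped a cone into the $E_0$-class of a real $r$, then any $x \ge_T r$ in that cone would compute $\psi(x)$.
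So $\psi$ is not trivial on a cone.

\ref{eq:nonergodic}$\implies$\ref{eq:seeds}:
Let $\psi$ be a Borel homomorphism from $\equiv_T$ to $E_0$ that is not trivial on a cone.
Let $\nu$ be given by Theorem~\ref{thm:random}, and let $A$ be its countable set of atoms.
The preimage of each $E_0$-class is an invariant Borel set containing no cone, so it is disjoint from a cone.
Hence there is a real $c_0$ such that $\psi(x) \notin A$ for all $x \ge_T c_0$.
It follows that $\nu(A) < 1$, since otherwise Theorem~\ref{thm:random} would give a cone on which $\psi(x) \in A$.
Apply Lemma~\ref{lem:extract} to the normalized restriction of $\nu$ to $\Cant \setminus A$, and let $g$ be the resulting map.

Let $E$ be a CBER on $X$, and let $N \subseteq X \times \Cant$ be Borel with $\lambda$-null sections.
The Borel set with sections
\[
N'_x := g^{-1}(N_x) \setminus A
\]
has $\nu$-null sections.
Let $c : X \to \Cant$ be the map that Theorem~\ref{thm:random} provides for $N'$.
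By Lemma~\ref{lem:into-turing}, there is a Borel homomorphism $h$ from $E$ to $\equiv_T$ with $h(x) \ge_T c(x) \oplus c_0$.
Then $\psi(h(x))$ lies in neither $N'_x$ nor $A$, so it does not lie in $g^{-1}(N_x)$.
Thus $\theta := g \circ \psi \circ h$ is a Borel homomorphism from $E$ to $E_0$ with $\theta(x) \notin N_x$ for all $x$.
\end{proof}

\section{Hyperfiniteness from seeds}
\label{sec:hyperfinite}

\subsection{Coalescing pointers}

\begin{definition}
\label{def:pointers}
Let $E$ be a CBER on $X$.
\defn{Coalescing pointers} for $E$ are Borel maps $p_n : X \times \Cant \to X$, for $n \in \N$, such that $p_n(x,\omega) \mathrel{E} x$ for all $x$ and $\omega$, and
\begin{equation}
\label{eq:coalesce}
\sum_n \lambda\{\omega \mid p_n(x,\omega) \ne p_n(y,\omega)\} < \infty
\end{equation}
whenever $x \mathrel{E} y$.
\end{definition}

The pairs $(x,y)$ satisfying \eqref{eq:coalesce} form an equivalence relation.
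So it suffices to check \eqref{eq:coalesce} on a set of pairs generating $E$.

\begin{proposition}
\label{prop:derandomize}
A CBER that has seeds and coalescing pointers is hyperfinite.
\end{proposition}
\begin{proof}
Using a bijection $\N \cong \N^2$, regard each $\omega \in \Cant$ as a sequence of columns $\omega^n \in \Cant$, each with distribution $\lambda$.
Two $E_0$-equivalent reals agree in all but finitely many columns.
Put
\[
N_x := \{\omega \mid \text{for some $y \mathrel{E} x$, we have $p_n(x,\omega^n) \ne p_n(y,\omega^n)$ for infinitely many $n$}\}.
\]
This defines a Borel set, whose sections are null by \eqref{eq:coalesce} and the Borel--Cantelli lemma.
Let $\theta$ be as in Definition~\ref{def:seeds}, and put $q_n(x) := p_n(x,\theta(x)^n)$.

If $x \mathrel{E} y$, then for all large $n$,
\[
q_n(x) = p_n(x,\theta(x)^n) = p_n(y,\theta(x)^n) = p_n(y,\theta(y)^n) = q_n(y).
\]
The second equality holds because $\theta(x) \notin N_x$, and the third because $\theta(x) \mathrel{E_0} \theta(y)$.
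Conversely, if $q_n(x) = q_n(y)$ for some $n$, then $x \mathrel{E} y$.
So $E$ is the increasing union over $m$ of the smooth relations ``$q_n(x) = q_n(y)$ for all $n \ge m$''.
It is hyperfinite by \ref{fact:DJK}.
\end{proof}

The rest of this section constructs coalescing pointers, with no assumption on seeds.
We freely regard $\omega \in (\Cant,\lambda)$ as a countable family of independent uniform random variables.
We write $\|\cdot\|$ for the $\ell^1$ norm.

\begin{lemma}
\label{lem:pick}
Let $K$ be a finite set.
There is a Borel map assigning to each probability vector $\mu$ on $K$ and each $\omega \in \Cant$ an element $\pick(\mu,\omega)$ of the support of $\mu$, such that
\[
\lambda\{\omega \mid \pick(\mu,\omega) \ne \pick(\mu',\omega)\} \le \|\mu - \mu'\| .
\]
\end{lemma}
\begin{proof}
Regard $\omega$ as a sequence of independent uniform points of $K \times [0,1)$, and put $R_\mu := \{(j,t) \mid t < \mu(j)\}$.
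Let $\pick(\mu,\omega)$ be the first coordinate of the first point that falls in $R_\mu$.
On the null set where there is none, take the least element of the support in a fixed ordering of $K$.
The picks for $\mu$ and $\mu'$ agree if the first point in $R_\mu \cup R_{\mu'}$ lies in $R_\mu \cap R_{\mu'}$.
This fails with probability
\[
\frac{\sum_j |\mu(j) - \mu'(j)|}{\sum_j \max(\mu(j),\mu'(j))} \le \|\mu - \mu'\| . \qedhere
\]
\end{proof}

\subsection{Amenable groups}

Following \cite{ET}, call a Borel graph of bounded degree \defn{uniformly Borel amenable} if for each $\eps > 0$ there are $R < \infty$ and a Borel family of probability measures $\mu_x$, supported on the ball of radius $R$ around $x$, such that $\|\mu_x - \mu_y\| \le \eps$ for adjacent $x,y$.

\begin{proposition}
\label{prop:uniform}
Let $G_0 \subseteq G_1 \subseteq \cdots$ be uniformly Borel amenable graphs of bounded degree on $X$.
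Then the connectedness relation of $\bigcup_n G_n$ has coalescing pointers.
\end{proposition}
\begin{proof}
Fix $n$, and take $R$ and $(\mu_x)$ for $G_n$ and $\eps = 2^{-n}$.
By \ref{fact:KST}, applied to the graph joining distinct points at $G_n$-distance $\le 2R+2$, there is a Borel map $\kappa$ from $X$ to a finite set that is injective on each $G_n$-ball of radius $R+1$.
Let $p_n(x,\omega)$ be the unique point in the support of $\mu_x$ whose color is $\pick(\kappa_*\mu_x,\omega)$.

If $x,y$ are adjacent in $G_n$, then $\kappa$ is injective on the union of the supports of $\mu_x$ and $\mu_y$.
So $p_n(x,\omega) = p_n(y,\omega)$ whenever the picked colors agree, which fails with probability at most $2^{-n}$.
Each edge of $\bigcup_n G_n$ lies in all but finitely many $G_n$, so \eqref{eq:coalesce} holds for it.
\end{proof}

\begin{corollary}
\label{cor:groups}
The orbit equivalence relation of any Borel action of a countable amenable group $\Gamma$ has coalescing pointers.
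\end{corollary}
\begin{proof}
Write $\Gamma$ as an increasing union of finite symmetric sets $S_n$, and let $G_n$ be the Schreier graph of $S_n$.
The subgroup $\langle S_n \rangle$ is amenable.
So for each $\eps > 0$ it contains a finite nonempty $\Phi$ with $|\Phi s \mathbin{\triangle} \Phi| \le \eps|\Phi|$ for all $s \in S_n$.
Let $\mu_x$ be the image of the uniform measure on $\Phi$ under $\gamma \mapsto \gamma x$.
Then $\mu_{sx}$ is the image of the uniform measure on $\Phi s$ under the same map, so $\|\mu_x - \mu_{sx}\| \le \eps$.
Thus each $G_n$ is uniformly Borel amenable.
\end{proof}

\subsection{Subexponential separation}

\begin{proposition}
\label{prop:separation}
Let $\rho$ be a Borel extended metric on $X$ whose balls of finite radius are finite.
If $\liminf_{r \to \infty} r^{-1}\log k_\rho(r) = 0$, then the relation $\rho(x,y) < \infty$ has coalescing pointers.
\end{proposition}
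\begin{proof}
Put $p_0(x,\omega) := x$, and fix $n \ge 1$.
Choose $R \ge n$ such that $k := k_\rho(3R)$ is finite and
\[
\beta := \frac{\log(2k)}{R} \quad\text{satisfies}\quad \beta n \le 2^{-n}.
\]
Let $U_0,\dots,U_{k-1}$ be a Borel cover witnessing the value of $k_\rho(3R)$.
The classes of the equivalence relation on $U_i$ generated by the pairs at distance $\le 3R$ are finite; call them the \emph{components} of $U_i$.
Put
\[
w_i(x) := \max\Bigl(e^{-\beta\rho(x,U_i)} - \frac{1}{2k},\ 0\Bigr),
\qquad
W(x) := \sum_{i<k} w_i(x),
\qquad
\mu_x(i) := \frac{w_i(x)}{W(x)} .
\]
Since $x$ lies in some $U_i$, we have $W(x) \ge 1/2$.

If $w_i(x) > 0$, then $\rho(x,U_i) < R$.
The points of $U_i$ at distance $< R$ from $x$ then lie in a single component $C_i(x)$.
Let $p_n(x,\omega)$ be the least element of $C_i(x)$ in a fixed Borel linear order on $X$, where $i = \pick(\mu_x,\omega)$.

Suppose $\rho(x,y) \le n$.
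If $w_i(x)$ and $w_i(y)$ are both positive, then $C_i(x) = C_i(y)$, because $2R + n \le 3R$.
So the two pointers agree whenever the two picks do.
Moreover,
\[
|w_i(x) - w_i(y)| \le (e^{\beta n} - 1)\, e^{-\beta\rho(x,U_i)} \le (e^{\beta n} - 1)\Bigl(w_i(x) + \frac{1}{2k}\Bigr).
\]
Summing over $i$ gives $\|w(x) - w(y)\| \le 2(e^{\beta n} - 1)W(x)$.
Therefore
\[
\|\mu_x - \mu_y\| \le \frac{2\|w(x) - w(y)\|}{W(x)} \le 4(e^{\beta n} - 1) \le 8 \cdot 2^{-n}.
\]
By Lemma~\ref{lem:pick}, \eqref{eq:coalesce} holds for every pair at finite distance.
\end{proof}

For a Borel graph whose balls of radius $r$ have at most $V(r)$ points, \ref{fact:KST} in its sharp form \cite[4.6]{KST} gives $k_\rho(r) \le V(r)$.
So the proposition applies to graphs of uniformly subexponential growth.
It also applies when the asymptotic separation index is finite, since $k_\rho$ is then bounded, and when the Borel dimension growth is subexponential.

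\subsection{Commuting functions}

For countable-to-one functions, no finite coloring need separate the points of the averaging sets.
We replace Lemma~\ref{lem:pick} by a version that needs no coloring, at the cost of a logarithmic factor.

\begin{lemma}
\label{lem:walk}
There is a Borel map assigning to each finitely supported probability measure $\mu$ on $\Cant$ and each $\omega \in \Cant$ a point $\walk(\mu,\omega)$ in the support of $\mu$, with the following property.
If all atoms of $\mu$ and $\mu'$ have mass at least $1/M$, then
\[
\lambda\{\omega \mid \walk(\mu,\omega) \ne \walk(\mu',\omega)\} \le 2\log(2M)\, \|\mu - \mu'\| .
\]
\end{lemma}
\begin{proof}
Write $\mu(t)$ for $\mu([t])$.
Regard $\omega$ as a family of independent uniform variables $\xi_t \in [0,1)$ indexed by finite binary words.
Starting at the empty word, move from $t$ to $t0$ if $\xi_t < \mu(t0)/\mu(t)$, and to $t1$ otherwise.
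This walk visits only words of positive mass, so its limit $\walk(\mu,\omega)$ is in the support of $\mu$.
It visits $t$ with probability $\mu(t)$.

Let $\kappa := \mu + \mu'$, and let $\Delta := |\mu - \mu'|$ be the variation measure.
The event that both walks visit $t$ is independent of $\xi_t$.
So if $\mu(t),\mu'(t) > 0$, the probability that the walks first separate at $t$ is at most
\begin{align*}
\min(\mu(t),\mu'(t)) \left|\frac{\mu(t0)}{\mu(t)} - \frac{\mu'(t0)}{\mu'(t)}\right|
&= \frac{|\mu(t0)\mu'(t1) - \mu'(t0)\mu(t1)|}{\max(\mu(t),\mu'(t))} \\
&\le 2\,\frac{\kappa(t0)\Delta(t1) + \kappa(t1)\Delta(t0)}{\kappa(t)} .
\end{align*}
Sum this over $t$ and expand $\Delta$ into its atoms.
Using $1 - s \le -\log s$, the total is at most
\[
2\sum_y \Delta(\{y\}) \sum_{m} \Bigl(1 - \frac{\kappa(y|(m+1))}{\kappa(y|m)}\Bigr)
\le 2\sum_y \Delta(\{y\}) \log\frac{2}{\kappa(\{y\})} ,
\]
where $y$ ranges over the atoms of $\Delta$.
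Each such $y$ has $\kappa(\{y\}) \ge 1/M$, which gives the claim.
\end{proof}

\begin{proposition}
\label{prop:commuting}
The equivalence relation generated by pairwise commuting countable-to-one Borel functions $f_0,f_1,\dotsc : X \to X$ has coalescing pointers.
\end{proposition}
\begin{proof}
The relation is a CBER by Lusin--Novikov, and we may assume $X \subseteq \Cant$.
Let $\mu^n_x$ be the distribution of $f_0^{k_0} \cdots f_{n-1}^{k_{n-1}}(x)$, where the $k_i$ are independent and uniform in $\{0,\dots,2^n-1\}$.
Its atoms have mass at least $2^{-n^2}$.
By commutativity, $\|\mu^n_x - \mu^n_{f_i(x)}\| \le 2^{1-n}$ for $i < n$.
Put $p_n(x,\omega) := \walk(\mu^n_x,\omega)$.
By Lemma~\ref{lem:walk}, for $n > i$ the pointers of $x$ and $f_i(x)$ differ with probability at most $2^{2-n}(n^2+1)\log 2$, which is summable.
\end{proof}

\subsection{Proof of the main theorem}
\label{sec:conclusion}

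\begin{proof}[Proof of Theorem~\ref{intro:main}]
Suppose \ref{alt:A} fails.
By Theorem~\ref{thm:equiv}, every CBER has seeds.
The relations listed in \ref{alt:B} have coalescing pointers by Corollary~\ref{cor:groups} and Propositions~\ref{prop:separation} and~\ref{prop:commuting}.
So they are hyperfinite by Proposition~\ref{prop:derandomize}.
\end{proof}

Combining this with Theorem~\ref{thm:equiv} and the main theorem of \cite{BC} gives a statement about theories alone.

\begin{corollary}
If there is an interpretation $\Tdiag \to \Tlab \sqcup \TLN \sqcup \Tsep$ fixing the symbols $P_n$, then for every countable amenable group $\Gamma$ there is an interpretation $\T_\Z \to \T_\Gamma \sqcup \TLN \sqcup \Tsep$.
\qed
\end{corollary}

\begin{remark}
\label{rmk:limits}
Every hyperfinite CBER has coalescing pointers that ignore $\omega$: point to the least element of the $n$th finite class.
So if \ref{alt:A} fails, a CBER is hyperfinite exactly when it has coalescing pointers.
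The definition of an amenable CBER supplies measures whose defects tend to zero, while \eqref{eq:coalesce} asks for summable errors.
We do not know whether every amenable CBER, or every increasing union of hyperfinite CBERs, has coalescing pointers.
A positive answer would add these relations to alternative~\ref{alt:B}.
\end{remark}

\end{document}
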